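\documentclass[11pt,letterpaper]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[american]{babel}
\usepackage{amsthm,amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\PSPACE}{\textup{PSPACE}}

\begin{document}

\title{The graph coloring game is universal from four colors on}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the graph coloring game, Maker and Breaker take turns in properly coloring the vertices of a graph $G$ from a palette of $k$ colors, and Maker wins if every vertex receives a color. Let $W(G)$ be the set of all $k$ for which she can force a win, so that the game chromatic number is $\chi_g(G)=\min W(G)$. In 1999, Zhu asked whether $W(G)$ contains all integers beyond some function of $\chi_g(G)$.

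We show that every cofinite subset of $\{4,5,6,\ldots\}$ equals $W(G)$ for some graph $G$. In fact, the games with $4,5,\ldots,\ell$ colors on a single graph can encode unrelated quantified Boolean formulas. As a consequence, the game is \PSPACE-complete for every fixed number $k\ge4$ of colors, whereas the earlier reductions need an unbounded palette. We also prove that it is \PSPACE-hard to distinguish $\chi_g(G)=4$ from $\chi_g(G)>v(G)^{1/2-\epsilon}$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $G$ be a graph with $v(G)$ vertices, and fix a palette of $k$ colors. In the \emph{coloring game}, Maker and Breaker move alternately, with Maker going first. A move consists of giving an uncolored vertex a color that none of its neighbors has. Maker wins if the whole graph gets colored, and Breaker wins if all $k$ colors appear in the neighborhood of an uncolored vertex. We write
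$$W(G):=\{k\ge1 : \text{Maker has a winning strategy on $G$ with $k$ colors}\}.$$
This set contains every $k$ that exceeds the maximum degree of $G$. Its minimum is the \emph{game chromatic number} $\chi_g(G)$.

The game goes back to Brams and was rediscovered by Bodlaender \cite{bodlaender}; see \cite{bartnicki} for its history. Bounds on $\chi_g$ are known for forests \cite{faigle}, planar graphs \cite{zhu1999,zhu2008}, random graphs \cite{bohman,keuschsteger}, and many other classes. On line graphs, one obtains the edge coloring game and the game chromatic index. If the underlying graph has $n$ vertices and maximum degree $\Delta$, then Maker loses the edge game with fewer than $\Delta$ colors and wins it with $2\Delta-1$ or more. Building on work of Beveridge, Bohman, Frieze, and Pikhurko \cite{beveridge}, Keusch \cite{keusch} showed that $(2-c)\Delta$ colors suffice when $\Delta\ge C\log n$.

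All these results concern the least element of $W(G)$. How much does this element say about the rest of the set? Zhu \cite{zhu1999} asked whether $k\in W(G)$ implies $k+1\in W(G)$, and he also proposed the following much weaker form of monotonicity.

\begin{question}[Zhu \cite{zhu1999}, see also \cite{hollom}]\label{q:zhu}
Is there a function $f$ such that whenever Maker wins on a graph with $k$ colors, she also wins on it with $\ell$ colors for all $\ell\ge f(k)$?
\end{question}

For line graphs, the bounds above give a positive answer. Negative answers are known for two variants that restrict where the players may move: the connected game of Charpentier, Hocquard, Sopena, and Zhu \cite{charpentier}, and the game with a prescribed vertex order, which was treated by Hollom \cite{hollom}.

A second basic problem, raised by Bodlaender in 1991 \cite{bodlaender}, is the complexity of finding the winner. Costa, Pessoa, Sampaio, and Soares \cite{costa} proved \PSPACE-completeness when $k$ is part of the input, and Marcilon, Martins, and Sampaio \cite{marcilon} extended this to several variants. In these reductions, the number of colors grows with the encoded formula. We are not aware of a hardness result for any fixed number of colors, or of one that excludes a constant-factor approximation of $\chi_g$.

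\paragraph{Contribution of the paper.} We settle both problems for all palettes with at least four colors. Our main result says that the games with different numbers of colors on the same graph can be programmed independently of each other. By a \emph{quantified formula} we mean a fully quantified Boolean formula in prenex conjunctive normal form with non-empty clauses. Deciding whether such a formula is true is \PSPACE-complete \cite{stockmeyer}. This is the only external result that we use.

\begin{theorem}\label{thm:main}
For every $\ell\ge4$ there is a polynomial-time algorithm which, given quantified formulas $\psi_4,\ldots,\psi_\ell$, constructs a graph $G$ with
$$W(G)=\{k : 4\le k\le \ell \text{ and $\psi_k$ is true}\}\cup\{k : k>\ell\}.$$
In particular, a subset of $\{4,5,6,\ldots\}$ equals $W(G)$ for some graph $G$ if and only if it is cofinite.
\end{theorem}

Thus the answer to Question~\ref{q:zhu} is negative, and $f(k)$ does not exist for any $k\ge4$. There is, for example, a graph on which the winner alternates with the parity of $k$ throughout the range $4\le k\le 10^6$. The gaps of $W(G)$ can even be polynomially long in the order of the graph.

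\begin{theorem}\label{thm:longgap}
There exist $c>0$ and arbitrarily large graphs $G$ on which Maker wins with four colors, but loses with $k$ colors for every $k$ with $5\le k\le c\sqrt{v(G)}$.
\end{theorem}

Our last result gives the complexity for a fixed palette, together with a polynomial inapproximability bound that holds already for graphs of game chromatic number four.

\begin{theorem}\label{thm:hard}
For every fixed $k\ge4$, deciding whether $k\in W(G)$ and deciding whether $\chi_g(G)\le k$ are \PSPACE-complete problems. Moreover, for every $0<\epsilon<\frac12$ it is \PSPACE-hard to distinguish graphs with $W(G)=\{4,5,6,\ldots\}$ from graphs with
$$\chi_g(G)>v(G)^{1/2-\epsilon}.$$
\end{theorem}

The proofs remain valid if Breaker may skip turns, as in \cite{andres,keusch}.

The difficulty with a small palette is that a complicated graph usually lets Breaker win within a few moves, long before an encoded formula can matter. We overcome this with traps in which he is able to win, but only after a preparation whose length we can prescribe. Maker cannot stop the preparation. She can, however, disarm all traps by winning an auxiliary game quickly enough. The construction borrows three classical ideas. The preparation is a descent in a binary tree, as in the standard extremal example for the Erd\H{o}s--Selfridge theorem \cite{erdos}. The traps are modeled on the complete bipartite graph minus a perfect matching, a well-known example with large game chromatic number. Finally, formulas are encoded by sequences of forced moves, in the tradition of Schaefer \cite{schaefer}.

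\paragraph{Organization.} Section~\ref{sub:notations} defines the auxiliary game. In Section~\ref{sub:mainproof} we state a simulation lemma and three lemmas on gadgets, and we derive all theorems from them. The gadgets are built in Section~\ref{sub:missing}. Section~\ref{sec:simulation} proves the simulation lemma, and Section~\ref{sec:open} lists the questions that remain.

\section{Reduction to a board game}\label{sec:board}

\subsection{Notations}\label{sub:notations}

A \emph{board} is a finite bipartite graph $H$, whose vertices we call \emph{sites}. One side of $H$ consists of \emph{switches}, and the other side consists of \emph{fields} and \emph{cells}. Fields are \emph{reusable}, cells are \emph{single-use}, and each switch is of one of these two kinds. Some cells may be declared \emph{rigid}. We require that no switch is adjacent to two rigid cells.

In the \emph{board game with $q$ colors}, Maker and Breaker alternate, Maker starts, and there are three kinds of moves.
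\begin{enumerate}[(a)]
\item Put a color on a reusable site or on an unused single-use site, provided that no neighbor of the site carries this color.
\item \emph{Discard} an unused single-use site that is not rigid. The site then counts as used and never carries a color.
\item Pass.
\end{enumerate}
Colors are never removed. A reusable site can carry several colors, and it can receive the same color more than once.

A \emph{task} is a non-empty family of non-empty sets of fields, called its \emph{clauses}. The task is \emph{completed} if there is a color $c$ such that every clause contains a field on which Maker has put $c$. Different tasks may be completed with different colors. We also specify tasks by formulas built from fields with $\wedge$ and $\vee$; such a formula stands for the clauses of its conjunctive normal form. A \emph{gadget} is a board $H$ together with a non-empty set of tasks. Its \emph{size} is the number of sites plus the total number of clauses.

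We say that \emph{Breaker wins} a gadget with $q$ colors if he has a strategy that never uses a field and ensures that at every moment, some task is uncompleted.

For Maker we use a slightly different rule near rigid cells. Breaker is not allowed to put a color on a switch adjacent to an unused rigid cell. In return, he may make \emph{extra moves} of kind (a) on rigid cells and on switches adjacent to used rigid cells. Extra moves do not cost a turn and can be made at any time, even before Maker's first move. We say that \emph{Maker wins with delay $t$} if, under this rule, she has a strategy that
\begin{itemize}
\item in each turn puts a color on a field or a cell, and
\item completes all tasks within $v(H)$ of her moves and before Breaker's $(t+1)$-st pass.
\end{itemize}

\subsection{Main proof}\label{sub:mainproof}

The heart of the paper is the following lemma. It turns a conjunction of disjunctions of board games into a single coloring game, at the price of two additional colors.

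\begin{lemma}\label{lem:simulation}
For every integer $t\ge1$ there is a constant $C$ with the following property. Suppose we are given an integer $Q\ge2$ and a table of gadgets with at most $t$ rows and at most $t$ columns, in which every gadget has at most $t$ tasks. Let $n$ be the total size of the gadgets. Then one can construct, in time polynomial in $n$ and $Q$, a graph $G\supseteq K_4$ with $Q\le v(G)\le n^CQ^2$ such that the following holds for all $q\ge2$.
\begin{enumerate}[(i)]
\item If every row contains a gadget that Maker wins with $q$ colors and delay $t$, then $q+2\in W(G)$.
\item If $q\le Q$ and there is a row in which Breaker wins every gadget with $q$ colors, then $q+2\notin W(G)$.
\end{enumerate}
\end{lemma}

We apply it to three kinds of gadgets. The first detects that the palette is small, the second detects that it is large, and the third evaluates a formula.

\begin{lemma}\label{lem:small}
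For every $m\ge1$ there is a gadget $\cA_m$ with $m+1$ tasks that Maker wins with delay $3m+3$ if $2\le q\le m$, and that Breaker wins if $q>m$.
\end{lemma}

\begin{lemma}\label{lem:large}
For every $m\ge1$ there is a gadget $\cB_m$ with one task that Maker wins with delay $1$ if $q>m$, and that Breaker wins if $q\le m$.
\end{lemma}

\begin{lemma}\label{lem:formula}
From a quantified formula $\psi$ one can construct in polynomial time a gadget $\cF_\psi$ with one task such that for every $q\ge1$, Maker wins with delay $1$ if $\psi$ is true, and Breaker wins if $\psi$ is false.
\end{lemma}

These three lemmas are proved in Section~\ref{sub:missing}. We first deduce the theorems. Since the graphs of Lemma~\ref{lem:simulation} contain $K_4$, Maker always loses on them with at most three colors.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:simulation} with $t=3\ell$ and $Q=\ell$ to the table that has, for each $m\in\{2,\ldots,\ell-2\}$, the row
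$$\big(\cA_{m-1},\ \cB_m,\ \cF_{\psi_{m+2}}\big).$$
For fixed $\ell$, this takes polynomial time. Let $k\ge4$ and $q=k-2$. In a row with $m>q$, Maker wins the first gadget. In a row with $m<q$, she wins the second. If $k>\ell$, there are no other rows, and so $k\in W(G)$. If $k\le\ell$, there is also the row with $m=q$. When $\psi_k$ is true, Maker wins its third gadget, and again $k\in W(G)$. When $\psi_k$ is false, Breaker wins all three gadgets of this row, and hence $k\notin W(G)$.

Every cofinite subset of $\{4,5,\ldots\}$ is obtained by a suitable choice of true and false formulas. Conversely, $W(G)$ is always cofinite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:longgap}]
Apply Lemma~\ref{lem:simulation} with $t=9$ and arbitrary $Q$ to the table whose only entry is $\cA_2$. We get a graph with $Q\le v(G)=O(Q^2)$ on which Maker wins with four colors and loses with $5,\ldots,Q+2$ colors.
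\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
The game lasts for at most $v(G)$ rounds, so both decision problems are in \PSPACE. Apply Lemma~\ref{lem:simulation} with $t=1$ to the table whose only entry is $\cF_\psi$. If $\psi$ is true, then $W(G)=\{4,5,\ldots\}$. If $\psi$ is false, then $\chi_g(G)>Q+2$. Taking $Q=k$ proves that both decision problems are \PSPACE-hard. For the last statement, take $Q=n^D$, where $D$ is a fixed integer with $D/(C+2D)\ge\frac12-\epsilon$. The reduction is still polynomial, and $v(G)^{1/2-\epsilon}\le Q$.
\end{proof}

\subsection{Missing proofs}\label{sub:missing}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
The gadget forces Maker to name $m$ colors, after which Breaker has to name a different one. It has non-rigid cells $a_1,\ldots,a_m,g_1,\ldots,g_{m-1}$ and one rigid cell $x$. Each cell $v$ is the middle site of a path
$$v',\ s'_v,\ v,\ s''_v,\ v'',$$
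where $v',v''$ are fields and $s'_v,s''_v$ are reusable switches. The board is the disjoint union of these $2m$ paths. With the abbreviation $[v]:=v'\wedge v''$, the tasks are
\begin{align*}
\tau_i&:=[g_1]\vee\dots\vee[g_{i-1}]\vee[a_i]\qquad(1\le i\le m),\\
\tau_*&:=[g_1]\vee\dots\vee[g_{m-1}]\vee\Big([x]\wedge\big([a_1]\vee\dots\vee[a_m]\big)\Big).
\end{align*}

Let $2\le q\le m$. If a cell $v$ carries a color $c$, then its two switches never carry $c$. Maker can therefore put $c$ on $v'$ and $v''$ whenever she likes. We call this \emph{copying} $v$.

As long as Breaker has answered each move on a cell $a_j$ by discarding $g_j$, Maker uses her $i$-th move to put color $\min\{i,q\}$ on $a_i$. This is legal, because extra moves only affect the path of $x$. Suppose that for some $i<m$, Breaker answers differently. Then either he has colored $g_i$, or $g_i$ is unused and at most one color is forbidden there, in which case Maker colors it. She then copies $a_1,\ldots,a_i$, which completes $\tau_1,\ldots,\tau_i$, and she copies $g_i$, which completes all other tasks.

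Otherwise she colors all of $a_1,\ldots,a_m$. If $x$ is still unused at her next turn, its switches carry no color, and she colors it. As all $q$ colors occur on $a_1,\ldots,a_m$, one of these cells has the same color as $x$. Copying $a_1,\ldots,a_m,x$ thus completes all tasks. In both cases she makes at most $3m+3\le 10m=v(H)$ moves, which also bounds the delay.

Now let $q>m$. Breaker keeps a growing set of \emph{watched} cells and maintains the following property.
\begin{itemize}
\item[$(\ast)$] Let $v$ be watched and let $c$ be a color that $v$ does not carry. If $v'$ carries $c$, then so does $s''_v$, and if $v''$ carries $c$, then so does $s'_v$.
\end{itemize}
Suppose that Maker puts such a color $c$ on $v'$. Then $s'_v$ does not carry $c$, so by $(\ast)$ neither does $v''$, and Breaker can restore $(\ast)$ by putting $c$ on $s''_v$. The case of $v''$ is symmetric. If she puts the color of $v$ on $v'$ or $v''$, he passes. He always answers moves on the fields of watched cells in this way. Consequently, the two fields of a watched cell $v$ never share a color that $v$ does not carry.

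All other moves are handled in steps $i=1,\ldots,m$. In step $i$, the watched cells are $a_1,\ldots,a_i$ and $g_1,\ldots,g_{i-1}$. Among them, $a_i$ is unused and the $g_j$ are discarded. The paths of all other cells are untouched. Consider Maker's first move in step $i$ that is not on a field of a watched cell.
\begin{itemize}
\item If it does not put a color on $a_i$, Breaker discards $a_i$, unless Maker has just done so. Then $\tau_i$ is never completed.
\item If it puts a color on $a_i$ and $i<m$, he discards $g_i$ and starts step $i+1$.
\item If it puts a color on $a_i$ and $i=m$, he gives $x$ a color that does not occur on $a_1,\ldots,a_m$, and he starts watching $x$. Then $\tau_*$ is never completed.
\end{itemize}
After the first or the third case, he only maintains $(\ast)$ and passes otherwise.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:large}]
There are two fields $a$ and $b$, one reusable switch adjacent to $a$, and $m$ single-use switches adjacent to $b$. The task is $a\wedge b$.

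If $q>m$, Maker puts the colors $1,2,\ldots$ on $a$. As soon as Breaker fails to answer color $i$ by putting $i$ on a single-use switch, she puts $i$ on $b$ and completes the task. This happens for some $i\le m+1$. She needs at most $m+2\le v(H)$ moves, and Breaker passes at most once.

Let $q\le m$. Call a color \emph{dead} if some switch carries it. A dead color can never be on both fields. If Maker puts a color that is not dead on a field, Breaker puts it on a switch of the other field. After any other move, he puts a color that is not dead on the reusable switch, or passes if there is no such color. After each of his turns, only dead colors occur on the board. Every round uses up at most one single-use switch, and all colors are dead after at most $q\le m$ rounds. Hence his moves are always possible.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:formula}]
Let $y_1,\ldots,y_r$ be the variables of $\psi$ in the order of quantification. By adding a dummy variable, we may assume that $y_1$ is existential. The board has no cells. Its fields are the literals $y_i,\bar y_i$ for $1\le i\le r$, and further fields $g_1,\ldots,g_{r-1}$. The task has the clauses
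\begin{align*}
A_i&:=\{g_1,\ldots,g_{i-1},y_i,\bar y_i\} &&\text{for } 1\le i\le r,\\
A_D&:=\{g_1,\ldots,g_{r-1}\}\cup D &&\text{for every clause $D$ of $\psi$.}
\end{align*}
All switches are reusable. For every $i$ there is a switch $s_i$ with neighborhood $\{y_i,\bar y_i\}$, and for every clause $D$ of $\psi$ there is a switch $s_D$ with neighborhood $D$. Finally, let $i<r$. If $y_{i+1}$ is existential, there is one switch with neighborhood $\{g_i\}$. If $y_{i+1}$ is universal, there are two switches, with neighborhoods $\{g_i,y_{i+1}\}$ and $\{g_i,\bar y_{i+1}\}$.

Suppose that $\psi$ is true. Maker uses only color $1$. In her $i$-th move she puts it on $y_i$ or $\bar y_i$, which we read as making this literal true. If $i<r$ and Breaker does not answer by putting color $1$ on a switch adjacent to $g_i$, she puts it on $g_i$, and the task is completed. If he does answer in this way, she continues with $y_{i+1}$. For a universal variable, his answer leaves her exactly one literal, and she takes it. For an existential variable, both literals are possible, and she follows a winning strategy of the existential player for $\psi$. After $r$ such moves, every clause of $\psi$ is satisfied, so the task is completed. She makes at most $r$ moves, and Breaker passes at most once.

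Suppose that $\psi$ is false. Moves with different colors do not interact, so Breaker treats each color $c$ separately and always answers in the color just played. As long as Maker's $i$-th move with color $c$ is on $y_i$ or $\bar y_i$ and $i<r$, he plays on a switch adjacent to $g_i$. If $y_{i+1}$ is universal, he chooses the switch so that the remaining literal is the one prescribed by a winning strategy of the universal player. If Maker first deviates in her $i$-th move, where $i\le r$, he plays on $s_i$, and no field of $A_i$ ever carries $c$. If she makes $r$ moves without deviating, her literals miss some clause $D$ of $\psi$. He then plays on $s_D$, and no field of $A_D$ ever carries $c$. In all other situations he passes.
\end{proof}

\section{Simulating boards by graphs}\label{sec:simulation}

In this section we prove Lemma~\ref{lem:simulation}.

\subsection{The construction}\label{sub:construction}

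Put $N:=3t(t+1)+2$. For each row of the table we form three \emph{groups}, each consisting of $N$ copies of every gadget in that row. All copies are disjoint, and from now on $H$ denotes the union of their boards.

A \emph{goal} of a group is obtained by selecting one task from every copy in the group and taking the disjunction. Its clauses are thus all sets that arise as the union of one clause from each selected task. For a fixed color, the goal has a clause on which Maker has not used this color if and only if every selected task has one. It follows that
\begin{equation}\label{eq:goals}
\begin{gathered}
\text{all goals of a group are completed if and only if}\\
\text{all tasks of some copy in this group are completed.}
\end{gathered}
\end{equation}
Let $\cT$ be the set of all goals of all groups, and put
$$M:=2Q\big(v(H)+|\cT|+N+3\big).$$
The graph $G$ consists of the following parts.

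\paragraph{Guards.} Take four rooted complete binary trees in which every path from the root to a leaf has $N$ nodes. Their nodes are vertices of $G$, called \emph{guards}. The tree edges are \emph{not} edges of $G$. The \emph{guards of a leaf} $\gamma$ are the $N$ nodes on the path from the root to $\gamma$.

\paragraph{Traps.} For every leaf $\gamma$ and every $\tau\in\cT$ there is a \emph{trap} $(\gamma,\tau)$, which we say lies \emph{at} $\gamma$. It has its own \emph{targets} $x_1,\ldots,x_M$ and, for every $j\in\{1,\ldots,M\}$ and every clause $A$ of $\tau$, its own set $B(j,A)$ of $M$ \emph{burners}. The target $x_i$ is joined to all burners of the sets $B(j,A)$ with $j\ne i$. Every burner of the trap is joined to all guards of $\gamma$.

\paragraph{Board vertices.} A single-use site of $H$ is represented by one vertex, and a reusable switch by $M$ vertices. A field $f$ is represented by $M$ vertices of \emph{type} $(f,\Lambda)$ for every set $\Lambda$ of leaves. If two sites are adjacent in $H$, all vertices of one are joined to all vertices of the other. In addition, a vertex of type $(f,\Lambda)$ is joined to all burners of the sets $B(j,A)$ with $f\in A$, in all traps at leaves of $\Lambda$.

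\paragraph{Hubs.} We divide the vertices defined so far into three classes:
\begin{align*}
V_1&:=\{\text{guards, vertices of fields, non-rigid cells}\},\\
V_2&:=\{\text{burners, vertices of switches}\},\\
V_3&:=\{\text{targets, rigid cells}\}.
\end{align*}
Every edge defined so far has exactly one end in $V_2$. We add two adjacent \emph{hubs} $h_1$ and $h_2$, and we join $h_1$ to all of $V_2\cup V_3$ and $h_2$ to all of $V_1\cup V_3$. Finally, we add a disjoint $K_4$. With at least four colors, its vertices can always be colored.

\medskip
The numbers of guards and of goals are bounded in terms of $t$. Moreover, $v(H)\le3Nn$, and every goal has at most $n^{tN}$ clauses. Hence $M=O(nQ)$ for fixed $t$. Since $n\ge2$, we obtain $Q\le v(G)\le n^CQ^2$ for a suitable $C=C(t)$, and $G$ can be written down in polynomial time.

Consider the coloring game on $G$ with $q+2\ge4$ colors, and suppose that the hubs $h_1,h_2$ have received colors $\alpha_1,\alpha_2$. We call the other $q$ colors \emph{live}. For $i\in\{1,2\}$, all neighbors of a vertex of $V_i$ are adjacent to $h_i$. Therefore
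\begin{equation}\label{eq:safe}
\text{$\alpha_i$ remains available forever at every uncolored vertex of $V_i$}\qquad(i=1,2).
\end{equation}
Every other color that appears in $V_i$ is live, and only live colors appear in $V_3$.

The coloring of $G$ now defines a position of the board game with the $q$ live colors. A site carries a live color if one of its vertices has this color, and a single-use site is discarded if its vertex has color $\alpha_1$ or $\alpha_2$. Giving a live color to a board vertex is a legal move of kind (a). Giving a hub color to a single-use site is a legal move of kind (b), since this cannot happen to a rigid cell.

\subsection{Maker's strategy}\label{sub:maker}

We prove part (i) of Lemma~\ref{lem:simulation}. Maker opens by coloring $h_1$. Unless Breaker answers at $h_2$, she colors $h_2$ next. She uses Breaker's color if he has colored a vertex of $V_2$, and a new color otherwise. After this opening, no vertex of $V_2$ has a live color.

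The \emph{top guard} of a leaf is, among its guards that do not have color $\alpha_1$, the one closest to the root. A leaf is \emph{sealed} if its top guard has a live color. A sealed leaf stays sealed. During the \emph{main phase}, which follows the opening, Maker ensures that the following holds after each of her moves.
\begin{itemize}
\item[(I1)] All burners with a live color lie at sealed leaves.
\item[(I2)] No uncolored rigid cell has a neighbor with a live color.
\end{itemize}
She plays by three rules.
\begin{enumerate}
\item If Breaker has just given a live color to a burner at an unsealed leaf, she gives a different live color to the top guard of this leaf.
\item If Breaker has just given a live color to a neighbor of an uncolored rigid cell, she gives a different live color to this cell.
\item Otherwise we call Breaker's turn \emph{quiet}, and Maker moves on the board as described next.
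\end{enumerate}

The moves under Rule~3 are divided into \emph{stages}, one for each group. At the start of a stage, Maker selects in the group a copy of a gadget that she wins with delay $t$. She takes a copy in which nothing has been colored, apart from exchanges under Rule~2. She then follows her winning strategy in this copy until all its tasks are completed. To put a color on a field $f$, she colors a vertex of type $(f,\Lambda)$, where $\Lambda$ is the current set of unsealed leaves. The main phase ends with the last stage.

She translates Breaker's play as follows. An exchange under Rule~2 in the selected copy counts as two extra moves of Breaker, first on the rigid cell and then on the switch. All other exchanges under Rules~1 and~2 are ignored. Between two consecutive moves under Rule~3, Breaker has exactly one quiet turn. If it gives a live color to a vertex of the selected copy or discards one of its sites, it counts as that move. Otherwise it counts as a pass. A quiet turn never puts a color on a switch adjacent to an unused rigid cell, so the translated play obeys the rules of Section~\ref{sub:notations}.

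We check by induction that Maker can follow this strategy. Call a turn of Breaker \emph{stray} if it is his first turn of the game, a quiet turn just before a stage, or a quiet turn that counts as a pass. There are at most $3t$ stages, and each contains at most $t$ passes. Hence, up to any moment of the main phase, the number of stray turns is at most
\begin{equation}\label{eq:stray}
1+3t(t+1)<N.
\end{equation}

\emph{Rule 1.} So far, guards have received color $\alpha_1$ only in stray turns. By \eqref{eq:stray}, every leaf has a top guard. Suppose that Breaker gives the live color $c$ to a burner at an unsealed leaf, and let $g$ be the top guard of this leaf. Then $g$ is uncolored. It is also the top guard of every other leaf of its subtree, so all these leaves are unsealed. By (I1), $c$ is the only live color in the neighborhood of $g$. Since $q\ge2$, Maker can give $g$ another live color, and this restores (I1).

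\emph{Rule 2.} Breaker has colored a switch vertex, which has only one rigid neighbor. By (I2), this cell now sees just one live color. Maker can give it another one, and this restores (I2).

\emph{Rule 3.} Before the stage of a group begins, every quiet turn played in this group was stray. By \eqref{eq:stray}, one of the $N$ copies of the required gadget can be selected. A legal board move on a cell is clearly legal in $G$. Now consider a legal board move that puts $c$ on a field $f$. Maker makes at most $v(H)$ moves under Rule~3, so at most $2v(H)+1<M$ field vertices are colored, and there is an uncolored vertex of type $(f,\Lambda)$. Its neighbors are $h_2$, vertices of switches that do not carry $c$, and burners at unsealed leaves. By (I1), it can receive $c$.

\medskip
We claim that at the end of the main phase, every trap $(\gamma,\tau)$ has a live color that none of its burners has or can ever get. If $\gamma$ is sealed, the color of its top guard has this property. Suppose that $\gamma$ is not sealed. Then $\gamma$ belongs to every set $\Lambda$ that Maker has used. By \eqref{eq:goals}, the goal $\tau$ is completed, say with color $c$. Every clause $A$ of $\tau$ contains a field on which Maker has put $c$, and the vertex that she used is adjacent to all burners in the sets $B(j,A)$ of this trap. Hence every burner of the trap has a neighbor of color $c$, which proves the claim.

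The only neighbors of a target are the hubs and burners of its own trap. So by the claim, no target can run out of colors. By \eqref{eq:safe}, the same holds for $V_1\cup V_2$, and only the rigid cells remain to be protected. For the rest of the game, Maker continues to apply Rule~2. When it does not apply, she colors any uncolored vertex, using $\alpha_2$ if the vertex lies in $V_2$. This preserves (I2). Thus the whole graph gets colored, and part (i) is proved.

\subsection{Breaker's strategy}\label{sub:breaker}

We now prove part (ii). Let $2\le q\le Q$, and fix a row in which Breaker wins every gadget. As long as a hub is uncolored, Breaker colors a hub. This is possible because at most three vertices are colored at such a moment. When both hubs have their colors, at most two other vertices are colored. Breaker chooses one of the three groups of the row in which no board vertex is colored.

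From now on, a move of Maker is \emph{relevant} if it changes the board position in this group. Breaker answers a relevant move in the same copy, following his winning strategy there. In all other turns, including those in which this strategy tells him to pass, he \emph{attacks} as described below. Attacks color only guards and burners, so they do not change the board position. By \eqref{eq:goals}, the chosen group has an uncompleted goal at all times.

There are at most $q\cdot v(H)$ relevant moves, and we will see that Breaker wins after at most $N+q|\cT|$ attacks. Until then, the number of colored vertices is at most
\begin{equation}\label{eq:length}
2\big(2+q\cdot v(H)+N+q|\cT|\big)+1<M.
\end{equation}
In particular, every reusable switch still has an uncolored vertex. Vertices of switches and cells have no neighbors except board vertices and hubs, and discarding is possible by \eqref{eq:safe}. Since Breaker never uses a field, all his answers on the board can be carried out in $G$.

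If Maker colors a guard or a vertex of a trap, then Breaker attacks immediately afterwards. So she colors at most one such vertex between two consecutive attacks. Including the opening, she colors at most three before the first attack.

\paragraph{The first $N$ attacks.} Call a guard \emph{clean} if all guards in its subtree and all traps at the leaves of this subtree are entirely uncolored. At the first attack, one of the four roots is clean, and Breaker gives it color $\alpha_1$. At the next attack, one of the two children of this root is still clean, and he gives it color $\alpha_1$ as well. He continues downwards in this way. After $N$ attacks, he has reached a leaf $\gamma$ such that all guards of $\gamma$ have color $\alpha_1$ and all traps at $\gamma$ are uncolored.

\paragraph{The remaining attacks.} Breaker has won as soon as all $q$ live colors appear on the burners of one trap. Indeed, by \eqref{eq:length} this trap has an index $i$ such that $x_i$ and all sets $B(i,A)$ are uncolored. The target $x_i$ is then adjacent to both hubs and to all colored burners of the trap, so it sees all $q+2$ colors.

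Until this happens, he ensures that the following holds after each attack.
\begin{itemize}
\item[(I3)] If $\tau$ is an uncompleted goal of the chosen group, then every color on a target of the trap $(\gamma,\tau)$ also appears on a burner of this trap.
\end{itemize}
This is true after the $N$-th attack. Consider a later attack. If (I3) is violated, then Maker has just colored a target $x_j$ in such a trap $(\gamma,\tau)$, with a live color $c$ that is missing from its burners. In this case Breaker selects these $\tau$, $c$, and $j$. Otherwise he selects any uncompleted goal $\tau$ of the group, any live color $c$ that is missing from the burners of $(\gamma,\tau)$, and any index $j$. In both cases, no target of the trap other than $x_j$ has color $c$.

Since $\tau$ is uncompleted and only Maker has played on the fields of the group, $\tau$ has a clause $A$ in which no field carries $c$. By \eqref{eq:length}, the set $B(j,A)$ of the trap contains an uncolored burner. Its neighbors are $h_1$, the guards of $\gamma$, the targets $x_i$ with $i\ne j$, and vertices of fields in $A$. None of them has color $c$. Breaker gives color $c$ to this burner, after which (I3) holds.

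Each of these attacks adds a new live color to the burners of one of the $|\cT|$ traps at $\gamma$. Hence Breaker wins after at most $q|\cT|$ of them. This proves part (ii) and completes the proof of Lemma~\ref{lem:simulation}. \qed

\section{Open problems}\label{sec:open}

Our construction spends two colors on the hubs, and Maker needs two live colors for Rules~1 and~2. It therefore says nothing about the game with three colors. Does $3\in W(G)$ imply that $W(G)$ contains all integers beyond an absolute constant? Can one decide in polynomial time whether $3\in W(G)$? We also do not know whether the exponent $\frac12$ in Theorems~\ref{thm:longgap} and~\ref{thm:hard} can be raised to $1$.

It would be interesting to see how much of Theorem~\ref{thm:main} survives in special graph classes, above all in the edge coloring game of \cite{beveridge,keusch}. There, all gaps of the winning set lie between $\Delta$ and $2\Delta-1$, and the game chromatic index can be approximated within a factor of two. So the analogues of Theorem~\ref{thm:longgap} and of our inapproximability bound fail. Whether gaps can occur at all in the edge game, and whether computing the game chromatic index is \PSPACE-hard, are questions that our method leaves open.

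\end{document}
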